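\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\n}{\mathbf n}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[The cubic threshold for NLS on 3-manifolds]
{Refocusing quasimodes and the cubic threshold for nonlinear Schr\"odinger
equations on compact three dimensional manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Burq, G\'erard and Tzvetkov proved that defocusing sub-quintic Schr\"odinger
equations have a global Lipschitz flow in $H^1(S^3)$ and in $H^1(S^2\times S^1)$,
and conjectured that the same holds on every compact three dimensional manifold.
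We prove the conjecture for nonlinearities of degree $\alpha\le 3$ and disprove it
for every $\alpha>3$. The counterexample rests on the construction of a smooth
metric for which none of their Strichartz estimates with loss can be improved by
a power of the frequency.
\end{abstract}

\maketitle

\section{Introduction}

In this paper $(M,g)$ is a smooth compact Riemannian manifold of dimension three,
without boundary, and $\Delta$ is its Laplace--Beltrami operator. We are interested
in the Cauchy problem
\begin{equation}\label{nls}
iu_t+\Delta u=F(u),\qquad u|_{t=0}=u_0 .
\end{equation}
As in \cite{BGT05}, we take $F=\partial V/\partial\bar z$, where
$V\in C^\infty(\C;\R)$ depends only on $|z|$ and satisfies, for some $\alpha>1$,
\begin{equation}\label{growth}
|\nabla^kV(z)|\le C_k(1+|z|)^{1+\alpha-k},\qquad k\ge 0 .
\end{equation}
The mass $\int|u|^2$ and the energy $\int(|\nabla u|^2+V(u))$ of a smooth solution
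are constant in time. Together they bound its $H^1$ norm if
\begin{equation}\label{defoc}
V(z)\ge -C(1+|z|)^\beta\quad\text{for some }\beta<10/3 .
\end{equation}

Assume \eqref{defoc} and $\alpha<5$. The main theorem of Burq, G\'erard and Tzvetkov
\cite{BGT05} states that, on $S^3$ and on $S^2\times S^1$, equation \eqref{nls} has
a global flow which is Lipschitz on bounded subsets of $H^1$. Bourgain \cite{Bo} had
treated the torus. These results were later extended to the critical power
$\alpha=5$: see \cite{HTT,IP} for the torus, \cite{He,PTW} for the sphere and Zoll
manifolds, and \cite{HS} for $S^2\times S^1$, the data being small in the global
results of \cite{HTT,He,HS}. The logarithm in the bilinear eigenfunction estimate of
\cite{BGT05} has also been removed, on $S^3$ in \cite{DZZ} and in general in
\cite{GZZ}.

All these well-posedness theorems use arithmetic information on the spectrum. For an
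arbitrary metric, the Strichartz estimates of \cite{BGT04} give a Lipschitz flow
in $H^s$ for $s>1$ when $\alpha\le3$. They also give uniqueness of weak $H^1$
solutions of the defocusing cubic equation, but no Lipschitz bound in $H^1$. It was
conjectured in the introduction of \cite{BGT05} that the theorem proved there holds
on any three dimensional manifold. We determine the powers for which this is true.

\begin{theorem}\label{thm1}
Let $(M,g)$ be arbitrary. Assume \eqref{growth} with $\alpha\le3$, and
\eqref{defoc}. There is a space $Y\subset C(\R;H^1(M))$ in which \eqref{nls} has
exactly one solution for each $u_0\in H^1(M)$. Moreover:
\begin{enumerate}
\item for each $T>0$, the solution in $C([-T,T];H^1)$ is a Lipschitz function of
$u_0$ on bounded subsets of $H^1$;
\item if $u_0\in H^\sigma$ with $\sigma\ge1$, then $u(t)\in H^\sigma$ for all $t$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm2}
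Every compact three dimensional manifold $M$ carries a smooth metric with the
following property. Let $3<\alpha\le5$, let $F$ be as above with
$F(z)=(1+o(1))|z|^{\alpha-1}z$ as $|z|\to\infty$, and let
\[
1\le s<\frac32-\frac1{\alpha-1}.
\]
Then there are times $t_n\to0$ and smooth solutions $u_n,\tilde u_n$ of \eqref{nls}
on $[0,t_n]$ such that
\[
\|u_n(0)\|_{H^s}+\|\tilde u_n(0)\|_{H^s}\longrightarrow0,\qquad
\frac{\|u_n(t_n)-\tilde u_n(t_n)\|_{H^s}}{\|u_n(0)-\tilde u_n(0)\|_{H^s}}
\longrightarrow\infty .
\]
\end{theorem}

A few comments are in order. Theorem \ref{thm2} applies with $s=1$ to the defocusing
nonlinearity $F(z)=(1+|z|^2)^{(\alpha-1)/2}z$, and the powers $\alpha>5$ are excluded
on every manifold by the appendix of \cite{BGT05}. Hence \emph{the conclusion of the
main theorem of \cite{BGT05} holds for all metrics if and only if $\alpha\le3$}. The
small data theorems for $\alpha=5$ do not extend to all metrics either.

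The index $\frac32-\frac1{\alpha-1}$ is the one above which the
$L^{\alpha-1}_tL^\infty_x$ contraction argument of \cite{BGT04} works. For instance,
the condition $s>5/4$ for the quintic equation on a general manifold is optimal up
to the endpoint.

What fails in Theorem \ref{thm2} is the Lipschitz bound. We do not decide whether,
for $3<\alpha<5$, the flow has some weaker modulus of continuity, nor whether all
smooth defocusing solutions are global.

We now come to the linear result behind Theorem \ref{thm2}. It is proved in
\cite{BGT04} that, if $f$ has frequency of order $N$, then
\begin{equation}\label{bgt}
\|e^{it\Delta}f\|_{L^p([0,1];L^q(M))}\le CN^{\frac32-\frac3q-\frac1p}\|f\|_{L^2},
\qquad p\ge2,\quad q<\infty,\quad\frac2p+\frac3q\le\frac32 .
\end{equation}
This is $1/p$ derivative worse than the Euclidean estimate. The sphere shows that the
loss is necessary for $(p,q)=(2,6)$. For $p>2$ the loss can be lowered on spheres and
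tori, and there is a logarithmic gain in nonpositive curvature \cite{HuS}. To our
knowledge it was not known whether the exponent can be lowered in general; the
question is recalled in \cite{BSS}.

\begin{theorem}\label{thm3}
Every compact three dimensional manifold carries a smooth metric for which there are
$N_j\to\infty$, times $T_j=N_j^{-o(1)}\to0$, and functions $f_j$ with
$\|f_j\|_{L^2}=1$ and $\sqrt{-\Delta}$-spectrum in $[N_j/2,2N_j]$, such that
\[
\|e^{it\Delta}f_j\|_{L^p([0,T_j];L^q(M))}\ge N_j^{\frac32-\frac3q-\frac1p-o(1)}
\qquad\text{for all }1\le p,q\le\infty .
\]
\end{theorem}

These solutions concentrate $N^{1-o(1)}$ times at one point, at scale $1/N$. They are
sums of $N^{1-o(1)}$ quasimodes which all focus at that point, and whose energies lie
in one arithmetic progression of step $R=N^{1-o(1)}$. The quasimodes live in a ball
made of two parts. A fixed cap produces the focusing. In a warped cylinder attached
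to the cap, a sequence of unstable closed geodesics acts as weak mirrors and moves
each energy into the progression. Smoothness of the metric allows only $N^{o(1)}$
mirrors. This is enough because, for $R$ a product of small primes, the Chinese
remainder theorem represents $n^2$ modulo $R$ by a trigonometric polynomial with very
few terms.

Several of our tools come from earlier work. Quantization near the top of a barrier
is studied in \cite{CP}, and quasimodes of warped products are used in \cite{Ch} to
prove lower bounds in Strichartz estimates. The cap was suggested by the umbilic
points of ellipsoids, see \cite{STZ}. Theorem \ref{thm2} ends with a phase decoherence
argument, as in \cite{BGT02,CCT}. The proof of Theorem \ref{thm1} follows the scheme
of Herr, Tataru and Tzvetkov \cite{HTT}, including their orthogonality in time. Its
new input is a gain over Hani's bilinear estimate \cite{Ha}, valid for every metric.

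The plan is the following. Section \ref{sec2} contains the construction of the metric
and the proof of Theorem \ref{thm3}. Section \ref{sec3} collects known estimates and
function spaces. In Section \ref{sec4} we prove the bilinear estimate and deduce
Theorem \ref{thm1}. In Section \ref{sec5} we show that Theorem \ref{thm2} holds for
any metric as in Theorem \ref{thm3}.

\section{Refocusing quasimodes}\label{sec2}

Let $Z_k$ be the $L^2$-normalized zonal harmonic of degree $k$ on $S^2$. We put
$\nu=k+\frac12$, so that $-\Delta_{S^2}Z_k=(\nu^2-\frac14)Z_k$.

\subsection{A first reduction}
Theorem \ref{thm3} follows from two propositions. The first one provides the cap.

\begin{proposition}\label{cap}
There is a Riemannian manifold $X$, diffeomorphic to $\R^3$, whose end is
$(-2,\infty)_y\times S^2$ with the metric $dy^2+2g_{S^2}$. There are constants
$S_0,T_0,c_0\in\R$ and $c>0$, and functions $\varphi_N$ supported outside the end,
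with $\|\varphi_N\|_{L^{q'}}\le CN^{3/q}$ for $1\le q\le\infty$, such that the
following holds. If $N$ is large, $N\le k\le(1+c)N$ and $|e|\le1$, there is a smooth
function $u$ on $X_1=X\setminus\{y>1\}$ satisfying
\[
\|u\|_{L^2(X_1)}+\|(\Delta+\nu^2+\nu e)u\|_{L^2(X_1)}\le C,\qquad
|\langle u,\varphi_N\rangle|\ge cN,
\]
and equal for $0\le y\le1$ to $v_{\nu,e}(y)Z_k$, where
\[
v_{\nu,e}(y)=\cos\Big(\frac{\nu+e}{\sqrt2}\,y+\nu S_0+eT_0+c_0\Big).
\]
\end{proposition}

The second one is one dimensional. Let $\mathcal U$ be the set of smooth functions
$U:[0,4]\to[0,\frac34)$ which equal $\frac12$ on $[0,1]$ and which, for some
$b\in(1,3)$, are positive on $[0,b)$ and vanish on $[b,4]$.

\begin{proposition}\label{circuit}
Let $U_0\in\mathcal U$, $0<\delta<1/10$ and $m\ge3$. Let $N$ be a large enough
integer and $K=\lfloor N^{1-3\delta}\rfloor$. There are $U\in\mathcal U$ with
$\|U-U_0\|_{C^m}\le1/\log N$, integers $1\le Q\le N^\delta$ and
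$N^{1-4\delta}\le R\le N$, and, for $0\le n\le K$, numbers $E_n\in[-N/4,N/4]$ and
functions $v_n\in C^\infty([0,4])$ vanishing near $4$, with the following properties.
Setting $\nu_n=N+Qn+\frac12$ and $\lambda_n^2=\nu_n^2+E_n$, we have
$v_n=v_{\nu_n,E_n/\nu_n}$ on $[0,\frac12]$, and
\[
\lambda_n^2-\lambda_0^2\in R\Z,\qquad
\|v_n\|_{L^2}+\|v_n''+(\nu_n^2U+E_n)v_n\|_{L^2}\le N^{\delta/5}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm3}]
Start from any element of $\mathcal U$ and apply Proposition \ref{circuit}
repeatedly. At step $j$ take $\delta_j=1/(j+10)$, $m=j+2$, and $N_j>N_{j-1}$ so large
that $N_j^{\delta_j}\ge j$ and $1/\log N_j\le2^{-j}N_{j-1}^{-2}$. The resulting
functions $U^{(j)}$ converge in $C^\infty$ to some $U$ with values in $[0,\frac34]$,
and $\|U-U^{(j)}\|_{L^\infty}\le N_j^{-2}$. On $\{0\le y\le4\}$, replace the metric of
$X$ by
\[
dy^2+w(y)^2g_{S^2},\qquad w=(1-U)^{-1/2}.
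\]
Embed the ball $X\setminus\{y>4\}$ in $M$ and extend its metric in any smooth way.
From now on we omit $j$; constants are independent of $j$, and $o(1)$ refers to
$j\to\infty$.

On the cylinder,
\[
(\Delta+\nu^2+E)(w^{-1}vZ_k)=w^{-1}\Big(v''+(\nu^2U+E)v+
\Big(\frac{1-U}4-\frac{w''}w\Big)v\Big)Z_k .
\]
Glue $\sqrt2\,w^{-1}v_nZ_{N+Qn}$ to the function of Proposition \ref{cap}, extend by
zero, and multiply by a unimodular constant. We get $u_n\in C^\infty(M)$ with
\[
\|u_n\|_{L^2}+\|(\Delta+\lambda_n^2)u_n\|_{L^2}\le CN^{\delta/5},\qquad
\langle u_n,\varphi_N\rangle\ge cN .
\]
Let $\tilde u_n$ be the spectral projection of $u_n$ on
$\{|\Delta+\lambda_n^2|\le N^{\delta/2}\}$. These functions are orthogonal, since
$\lambda_{n+1}^2-\lambda_n^2\ge N$. By H\"ormander's bound \eqref{cluster} below, the
projection of $\varphi_N$ on $\{|\Delta+\lambda_n^2|\le N\}$ has norm at most $CN$.
Also $\|\varphi_N\|_{L^2}\le CN^{3/2}$. Treating this window and its complement
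separately, we find
\[
|\langle u_n-\tilde u_n,\varphi_N\rangle|
\le CN^{\delta/5}(N^{-\delta/2}N+N^{-1}N^{3/2})=o(N).
\]
In the same way, for $0\le t\le T:=N^{-\delta}$,
\[
|\langle(e^{it(\Delta+\lambda_n^2)}-1)\tilde u_n,\varphi_N\rangle|
\le CTN^{\delta/2}N^{\delta/5}N=o(N).
\]
Let $f=\sum_n\tilde u_n$, so that $\|f\|_{L^2}\le CK^{1/2}N^{\delta/5}$. The numbers
$\lambda_n^2-\lambda_0^2$ belong to $R\Z$ and are $O(N^{2-2\delta})$. Hence
$e^{-it(\lambda_n^2-\lambda_0^2)}=1+o(1)$ when $t$ is within $N^{-2}$ of
$\frac{2\pi}R\Z$. Such times fill a subset of $[0,T]$ of measure at least
$cN^{-1-5\delta}$, and there $|\langle e^{it\Delta}f,\varphi_N\rangle|\ge cKN/2$. By
H\"older's inequality,
\[
\|e^{it\Delta}f\|_{L^p([0,T];L^q)}\ge c'N^{\frac32-\frac3q-\frac1p-7\delta}\|f\|_{L^2}.
\qedhere
\]
\end{proof}

\subsection{Construction of the cap and of its Lagrangian}
We prove Proposition \ref{cap}. We need a family of rays which come in from the end,
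an open set of which pass through one point, and which return to the end rotated
rigidly and with a common delay. Time plays no role in this subsection, and $s,t$
denote angles.

\smallskip\noindent\emph{Step 1. A caustic with a corner.}
Let $\n(\omega)=(\cos\omega,\sin\omega)$. Choose a smooth, even, $\pi$-periodic
function $\varrho\ge0$ which vanishes near $0$ and has mean value $1$. The curve
$\gamma(\omega)=\int_0^\omega\varrho\,\n'$ bounds a convex body $\mathcal C$. This
body is symmetric under $\iota(z_1,z_2)=(z_1,-z_2)$, and it has a corner at the
origin. Consider the oriented support lines
\[
z=\gamma(\omega)+r\n'(\omega),\qquad r\in\R,
\]
which we call rays. They pass through the origin for all small $\omega$. With the
covector $\n'(\omega)$ they form a Lagrangian cylinder, on which
$\n'\cdot dz=d\phi$ for $\phi=r+\int_0^\omega\varrho$.

For $z\notin\mathcal C$, the set of $\omega$ such that
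$(z-\gamma(\omega))\cdot\n(\omega)>0$ is an arc $(s-t,s+t)$ with $0<t<\pi/2$. The
point $z$ lies on the outgoing half $r>0$ of the ray $s-t$ and on the incoming half
$r<0$ of the ray $s+t$. For $t$ close to $\pi/2$, $(s,t)$ are coordinates on a
neighborhood of infinity, and $\iota$ acts by $s\mapsto-s$. Write the outgoing and
incoming values of $\phi$ as $x+Y$ and $x-Y$. Then $x$ is odd in $s$, $Y$ is even,
and $x-s$ and $Y$ are $2\pi$-periodic. Also $Y\to\infty$ at infinity. From
$d(x\pm Y)=\n'(s\mp t)$ we get $dx=\cos t\,\n'(s)$ and $dY=\sin t\,\n(s)$.
Differentiating the equations of the two support lines shows that
$(\partial_s\pm\partial_t)z$ is a positive multiple of $\n'(s\mp t)$. Therefore, with
$\beta=\tan^2t$,
\begin{equation}\label{web}
x_s>|x_t|,\qquad Y_s=\beta x_t,\qquad Y_t=\beta x_s,\qquad\beta>0,
\end{equation}
and the Euclidean metric is
\begin{equation}\label{metric}
(1+\beta)(dx^2+\beta^{-1}dY^2).
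\end{equation}

\smallskip\noindent\emph{Step 2. Passage to a cylinder.}
For any solution $(x,Y,\beta)$ of \eqref{web}, formula \eqref{metric} defines a metric
in which $|d(x\pm Y)|=1$. The gradient lines of $x\pm Y$ are the curves
$s\mp t=\mathrm{const}$. These curves are thus geodesics, with arc length $x\pm Y$.

Fix a large closed level curve $\{Y=Y_0\}$, and $t_0<\pi/2$ such that this curve lies
in $\{t<t_0\}$. Keep $x$ for $t\le t_0$ and continue it to all $t\in[t_0,\infty)$,
preserving its symmetries and the inequality $x_s>|x_t|$, in such a way that $x=s$
for large $t$. To do so, first replace $x(s,t)$ by $x(s,\vartheta(t))$, where
$0\le\vartheta'\le1$, $\vartheta(t)=t$ for $t\le t_0$, and $\vartheta$ is eventually a
constant smaller than $\pi/2$. Then interpolate slowly between the resulting function
of $s$ and $s$ itself.

We must continue $Y$ so that it is constant on the solutions of $dt/ds=-x_t/x_s$. The
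right side is bounded, odd and $2\pi$-periodic in $s$. Every solution is therefore
even about $s=0$ and about $s=\pi$, hence closed. So we may prescribe $Y$ on
$\{s=0\}$. We choose it with $Y_t>0$, equal to the Euclidean one near the curve
$\{Y=Y_0\}$, and equal to $t+\mathrm{const}$ for large $t$. With $\beta=Y_t/x_s$, the
system \eqref{web} holds above that curve, and nothing has changed near it.

We have built a surface $\Sigma\simeq\R^2$ with an isometric reflection $\iota$. On
its end the metric is $dy^2+2ds^2$, where $y=\sqrt2\,Y+\mathrm{const}$. We choose the
constant so that the end contains $\{y>-2\}$. The ray $\omega$ crosses the level $t$
of the end inwards at $s=\omega-t$ and outwards at $s=\omega+t$. The length between
the two crossings is $2t+2Y$, which does not depend on $\omega$.

\smallskip\noindent\emph{Step 3. Rotation.}
The fixed set of $\iota$ is a geodesic, the axis, which bounds a half-plane
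$\Sigma^+$. By a partition of unity, choose a smooth odd function $\rho$ on $\Sigma$,
positive in $\Sigma^+$, with $|d\rho|=1$ on the axis, equal to $z_2$ near
$\mathcal C$ and to $\sqrt2\sin s$ on the end. Let $X$ be obtained by rotating
$\Sigma^+$ about the axis, with metric $g_\Sigma+\rho^2d\psi^2$. The conditions on
$\rho$ make this metric smooth. It is flat near the origin and has the required end.

Meridian surfaces are totally geodesic copies of $\Sigma$. Rotating the unit
covectors of the rays gives a set $\Lambda\subset S^*X$ parametrized by
$(\omega,\psi,\tau)\in S^1\times S^1\times\R$. Here $\tau$ is arc length along the
ray, with $\tau=0$ at the incoming crossing of $\{y=0\}$. No ray is tangent to the
axis. Also no ray is the reflection of a ray, because $s$ increases along all rays in
the end. Hence the parametrization is an embedding. The angular momentum vanishes on
$\Lambda$, so $\Lambda$ is Lagrangian. The density $d\omega\,d\psi\,d\tau$ is
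invariant under the geodesic flow.

Over the end, $\Lambda$ has two components $\Lambda'\times\{\eta=\pm1/\sqrt2\}$, where
$\eta$ is dual to $y$, and $\Lambda'\subset S^*S^2$ is the torus of oriented great
circles through the poles. By Step 2, we have $\tau=-\sqrt2\,y$ on the incoming
component and $\tau=\sqrt2\,y+\tau_0$ on the outgoing one, with $\tau_0$ constant. On
both, the density is the same multiple of $ds\,d\psi\,dy$.

\smallskip\noindent\emph{Step 4. Quantization.}
We use Maslov's canonical operator \cite{MF,Du}. Let $\Lambda$ be a Lagrangian
submanifold of the unit cosphere bundle, with an invariant density. Suppose that
$h^{-1}\oint\xi\,dx-\frac\pi2\operatorname{ind}\in2\pi\Z$ on every loop, where
$\operatorname{ind}$ is the Maslov index. Then each $a\in C_0^\infty(\Lambda)$ defines
a function $\mathcal K_ha$, which is a finite sum of oscillatory integrals
$h^{-d/2}\int_{\R^d}e^{i\Phi(x,\theta)/h}b(x,\theta)\,d\theta$ whose phases
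parametrize pieces of $\Lambda$. On the critical set, $b$ is the product of the
localized symbol $a$, of a smooth nonvanishing factor, and of a unimodular constant
which is continued from chart to chart by the action and the index. Changing the
charts or the amplitudes off the critical set changes $\mathcal K_ha$ by $O(h)$ in
$L^2$. The norm $\|\mathcal K_ha\|_{L^2}$ tends to a fixed positive multiple of
$\|a\|_{L^2}$, and
\begin{equation}\label{maslov}
(-h^2\Delta-1)\mathcal K_ha=-2ih\,\mathcal K_h(\partial_\tau a)+O_{L^2}(h^2).
\end{equation}
All this is uniform for $a$ in a bounded subset of $C_0^\infty$.

On $\Lambda'$, a great circle has action $2\pi$ and index $2$, while an orbit of the
rotation has action and index $0$. So the loop condition holds for $h=1/\nu$ on
$\Lambda'$, and also on $\Lambda$, which retracts on a copy of $\Lambda'$. Let
$\mathcal K'_h$ be the operator of $\Lambda'$. Averaging over rotations, we may take
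$\mathcal K_h'1$ zonal, and \eqref{maslov} gives
$\|(\Delta_{S^2}+\nu^2)\mathcal K_h'1\|_{L^2}\le C$. The neighboring zonal eigenvalues
are at distance of order $\nu$. Hence $\mathcal K_h'1=c_kZ_k+O_{L^2}(h)$, with $|c_k|$
bounded above and below.

Take $a=e^{ie\tau/2}$, cut off in $\{y\ge3\}$. By \eqref{maslov},
$(\Delta+\nu^2+\nu e)\mathcal K_ha=O_{L^2}(1)$ on $X\setminus\{y\ge2\}$. By Step 3, on
$\{|y|<2\}$ the function $\mathcal K_ha$ is equal, up to $O_{L^2}(h)$, to a constant
of size comparable to $1$ times
\[
\Big(e^{-i(\nu+e)y/\sqrt2}+e^{i(\nu S+e\tau_0/2+\pi j/2)}\,e^{i(\nu+e)y/\sqrt2}\Big)Z_k .
\]
Here $S$ and $j$ come from the action and the index of a fixed path in $\Lambda$,
joining the two points above $y=0$ which lie over a given point of $\Lambda'$. They
do not depend on $k$ or $e$. Thus a multiple $u^0$ of $\mathcal K_ha$ satisfies
$\|D\|_{L^2(|y|<2)}\le Ch$, where $D=u^0-v_{\nu,e}Z_k$ and $S_0,T_0,c_0$ are suitably
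defined. We also have $\|(\Delta+\nu^2+\nu e)D\|_{L^2(|y|<2)}\le C$, so an integration
by parts gives $\|\nabla D\|_{L^2(-1<y<0)}\le C$. Let $\chi_0(y)$ be $0$ for $y\le-1$
and $1$ for $y\ge0$. Then $u=u^0-\chi_0D$ has the required form and $L^2$ bounds.

It remains to define $\varphi_N$. Let $\xi_0=\n'(0)$. In flat coordinates near
$(0,\xi_0)$, the manifold $\Lambda$ is $\{(r\xi,\xi):|\xi|=1\}$. Microlocally near
that point,
\[
u=\nu\int_{S^2}e^{i\nu x\cdot\xi}b(x,\xi)\,d\xi+O_{L^2}(h),
\]
with $b$ bounded in $C^\infty$ and $|b(0,\xi_0)|$ bounded below. Let $\chi\ge0$ be a
smooth function on $\R^3$, supported in a small ball about $\xi_0$ and equal to $1$
near $\xi_0$. Let $\varphi_N$ be the inverse Fourier transform of $\chi(\xi/N)$,
multiplied by a fixed cutoff equal to $1$ near $0$. Then
$\|\varphi_N\|_{L^{q'}}\le CN^{3/q}$ and
\[
\langle u,\varphi_N\rangle=\nu\int_{S^2}\chi(\nu\xi/N)\,b(0,\xi)\,d\xi+O(N^{1/2}).
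\]
If the ball and $c$ are small, this has modulus at least $cN$. Proposition \ref{cap}
is proved.\qed

\subsection{One dimensional estimates}
In the rest of this section, $A=O^*(B)$ means $|A|\le(\log N)^CB$ for large $N$, where
$C$ may depend on $U_0,\delta,m$. Let $N\le\nu\le2N$, $|E|\le N$ and $e=E/\nu$. To a
real solution of
\begin{equation}\label{ode}
v''+(\nu^2U+E)v=0
\end{equation}
we attach, where $U>0$, the complex amplitude
$z=U^{1/4}v-i\nu^{-1}U^{-1/4}v'$.

Recall the Liouville--Green theorem \cite[Ch.~6, Theorem 2.2]{Ol}. For
$\mathsf q>0$, the equation $v''+\mathsf qv=0$ has solutions
$\mathsf q^{-1/4}e^{\pm i\int\sqrt{\mathsf q}}(1+\epsilon_\pm)$, where
$|\epsilon_\pm|$ and $\mathsf q^{-1/2}|\epsilon_\pm'|$ are at most
$\exp\big(\int\mathsf q^{-1/4}|(\mathsf q^{-1/4})''|\big)-1$. Consequently, if $1/U$,
$U'$ and $U''$ are $O^*(1)$ on $[y_0,y_1]$, then $v=O^*(|z(y_0)|)$ there, and
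\begin{equation}\label{wkb}
z(y_1)=z(y_0)\exp\Big(i\int_{y_0}^{y_1}\Big(\nu\sqrt U+\frac e{2\sqrt U}\Big)dy\Big)
+O^*(|z(y_0)|/N).
\end{equation}

Fix smooth even functions $W_*$ and $\chi\ge0$ as follows: $W_*=x^2$ and $\chi=1$ for
$|x|\le\frac18$; $W_*=1$ and $\chi=0$ for $|x|\ge\frac14$; $W_*>0$ for $x\ne0$. Let
$0<\mu,\ell\le1$ have inverses $O^*(1)$, and let $0<d=O^*(1/N)$. A \emph{barrier} is
an interval $y=\bar y+\ell x$, $|x|\le\frac12$, on which
$U=\mu^2(W_*(x)+d\chi(x))$. Put
\[
\Omega=\nu\mu\ell,\qquad A=\ell e/\mu,\qquad a=\tfrac12(A+\Omega d),\qquad
\sinh\gamma=e^{-\pi a},
\]
\[
\Psi=\Omega\int_0^{1/2}\sqrt{W_*}+a\log\frac{\sqrt{2\Omega}}8
+\int_{1/8}^{1/2}\frac{A+\Omega d\chi}{2\sqrt{W_*}}
+\frac\pi4-\frac12\arg\Gamma\big(\tfrac12+ia\big).
\]

\begin{lemma}\label{barrier}
Let $\zeta\in\C$ and $\zeta'=e^\gamma\re\zeta+ie^{-\gamma}\im\zeta$. There is a real
solution of \eqref{ode} on the barrier, with $\|v\|_{L^2}=O^*(|\zeta|+|\zeta'|)$,
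whose amplitudes at the left and right ends are
\[
e^{-i\Psi}\zeta+O^*(|\zeta|/N)\qquad\text{and}\qquad
-ie^{i\Psi}\zeta'+O^*(|\zeta'|/N).
\]
\end{lemma}

\begin{proof}
In the variable $x$ the equation is
$v''+(\Omega^2W_*+\Omega(A+\Omega d\chi))v=0$. For $|x|\le\frac18$, the change
$X=\sqrt{2\Omega}\,x$ turns it into Weber's equation $v''+(X^2/4+a)v=0$, with
$a=O^*(1)$. Let
\[
\omega=\tfrac14X^2+a\log|X|+\tfrac\pi4-\tfrac12\arg\Gamma(\tfrac12+ia).
\]
By \cite[\S12.14(viii)]{DLMF}, Weber's equation has a solution asymptotic to
$e^{-\gamma/2}|X|^{-1/2}\cos\omega$ at $+\infty$ and to
$e^{\gamma/2}|X|^{-1/2}\sin\omega$ at $-\infty$. Combining it with its reflection, we
get a solution asymptotic to
\[
|X|^{-1/2}\re(\zeta e^{-i\omega})\ \text{ at }-\infty,\qquad
|X|^{-1/2}\re(-i\zeta'e^{i\omega})\ \text{ at }+\infty .
\]
Apply the Liouville--Green theorem from infinity. For $|X|\ge X_0:=C(1+|a|)$, these
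formulas and their derivatives hold with errors $O((1+a^2)/X^2)$ relative to
$|\zeta|$ and $|\zeta'|$ respectively. At $|x|=\frac18$ this is $O^*(1/N)$. Continuing
to $|x|=\frac12$ by the same theorem, and multiplying by a normalizing constant, we
obtain the stated amplitudes.

In this normalization, $v=O^*(|x|^{-1/2}(|\zeta|+|\zeta'|))$ for $|X|\ge X_0$. For
$|X|\le X_0$, note that $v_X^2+(X^2/4+a)v^2$ increases with $|X|$. Where
$X^2/4+a\ge0$, this bounds $v_X$, hence $v$, by $O^*(1)$ times the Cauchy data at
$\pm X_0$. Where $X^2/4+a<0$, the function $v^2$ is convex. So
$v=O^*(\Omega^{1/4}(|\zeta|+|\zeta'|))$ on this interval, whose length in $x$ is
$O^*(\Omega^{-1/2})$. The $L^2$ bound follows.
\end{proof}

Observe that $\zeta'=\cosh\gamma\,(\zeta+r\bar\zeta)$, where
$r=\tanh\gamma=(1+e^{2\pi a})^{-1/2}$. A barrier is thus a weak mirror when $a\gg1$.
When $a\ll-1$, it almost annihilates purely imaginary $\zeta$.

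\subsection{Choice of the barriers}
We prove Proposition \ref{circuit}. Put $\eta=N^{-\delta}$ and
$D=\lceil1/\delta\rceil$.

\smallskip\noindent\emph{Step 1. The energies.}
Let $R$ be the largest product $2\cdot3\cdot5\cdots$ of consecutive primes which does
not exceed $\eta^3N$. By Chebyshev's estimate its prime factors $\mathfrak p$ are
$O(\log N)$, so $\eta^3N=O^*(R)$. Define
\[
\mathcal F=\{j/\mathfrak p:\ \mathfrak p\mid R,\ |j|\le\mathfrak p\}\cup
\{j/(4\pi K):\ |j|\le10\log N\},
\]
and let $\mathcal F_l$ be the set of sums of $l$ elements of $\mathcal F$. Enumerate
the pairs $(l,\omega)$ with $1\le l\le D$ and $\omega\in\mathcal F_l$, each one twice,
as $(l_j,\omega_j)_{1\le j\le J}$. Then $\log N\le J=O^*(1)$. Put $\omega_{J+1}=0$.
Let $b$ be the first zero of $U_0$, fix $\ell_0\in(0,1)$ with $b+2\ell_0<3$, and set
\[
\ell=\frac{\ell_0}{2J+2},\qquad\mu=J^{-m},\qquad Q=\lceil(\mu\ell)^{-2}\rceil=O^*(1).
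\]

The difference $P(n)=\nu_n^2-\nu_0^2=(2N+1)Qn+Q^2n^2$ is a polynomial with integer
coefficients. Write $1/R=\sum_{\mathfrak p\mid R}c_{\mathfrak p}/\mathfrak p$ with
integers $c_{\mathfrak p}$. With braces denoting the fractional part, define
\[
E_n=E_*-R\sum_{\mathfrak p\mid R}\Big\{\frac{c_{\mathfrak p}P(n)}{\mathfrak p}\Big\},
\qquad E_*=-3\nu_0\frac\mu\ell\log N .
\]
Then $P(n)+E_n-E_*\in R\Z$, so $\lambda_n^2-\lambda_0^2\in R\Z$. Since $m\ge3$, we
have $E_n=o(N)$. Introduce the two small variables
\[
\xi_1=\frac{Qn}{\nu_0},\qquad\xi_2=\frac{E_n-E_*}{\nu_0},\qquad\text{so that}\quad
\nu_n=\nu_0(1+\xi_1),\quad E_n=E_*+\nu_0\xi_2 .
\]
Each term in $\xi_2$ has period $\mathfrak p$. For $\xi_1$, write
$n/2K=\arcsin(\sin(n/2K))$ and truncate the power series of $\arcsin$ at degree
$10\log N$. We conclude that, for $0\le n\le K$ and up to an error $O(N^{-2})$,
\begin{equation}\label{trig}
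\xi_i=\sum_{\omega\in\mathcal F}\hat\xi_i(\omega)e^{2\pi i\omega n},\qquad
\hat\xi_i(\omega)=O^*(\eta^3),\qquad i=1,2,
\end{equation}
the sums being real.

\smallskip\noindent\emph{Step 2. The potential.}
We take $U=U_0+\mu^2W$ with $W\ge0$ smooth. Outside $(b,b+\ell_0)$, the function $W$
is independent of $N$. It vanishes on $[0,1]$ and on $[b+2\ell_0,4]$, equals $1$ near
$b$ and near $b+\ell_0$, and is positive on $[b+\ell_0,b+2\ell_0)$. Divide
$[b,b+\ell_0]$ into $2J+2$ intervals of length $\ell$, which are alternately
\emph{spacers} and barriers. In the rescaled variable $x$, we take
$W=1+\varkappa_j\chi$ with $\varkappa_j\in[0,1]$ on the $j$-th spacer, and
$W=W_*+d_j\chi$ on the $j$-th barrier, for $1\le j\le J+1$.

At $\xi=0$ we have $A=-3\log N$. We choose $d_j$ so that, at $\xi=0$,
\[
r_j=\rho_j:=\eta^{l_j+1}\quad(j\le J),\qquad a_{J+1}=-\log N .
\]
Then $0<d_j=O^*(1/N)$. Thus $U\in\mathcal U$, and
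$\|U-U_0\|_{C^m}\le C\mu^2J^m\le1/\log N$. On $[0,b]$ we have $U\ge c\mu^2$, so
\eqref{wkb} applies there and on the spacers. Only the $\varkappa_j$ remain to be
chosen.

\smallskip\noindent\emph{Step 3. Reduction to a phase condition.}
Fix $n$ and write $\nu=\nu_n$, $e=E_n/\nu_n$. Let $\Phi_j$ be the sum of the following
phases: $\nu S_0+eT_0+c_0$; the phases \eqref{wkb} of $[0,b]$ and of the first $j$
spacers; $2\Psi_i-\pi/2$ for each barrier $i<j$; and $\Psi_j$. Define
\[
\zeta_1=2^{-1/4}e^{i\Phi_1},\qquad\zeta_{j+1}=e^{i(\Phi_{j+1}-\Phi_j)}\zeta_j' .
\]
As $\sum_{j\le J}\gamma_j=O^*(\eta^2)$, all the $|\zeta_j|$ are comparable to $1$. We
claim that it suffices to arrange that
\begin{equation}\label{goal}
\arg\zeta_{J+1}=\frac\pi2+O^*(1/N)\pmod\pi,\qquad0\le n\le K .
\end{equation}
Indeed, take $v_{\nu,e}$ on $[0,\frac34]$, where it solves \eqref{ode} up to $O(1)$.
Continue with exact solutions on $[\frac34,b]$, on the spacers and on the barriers,
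using \eqref{wkb} and Lemma \ref{barrier}. On barrier $j\le J$ use $\zeta=\zeta_j$. On
the last barrier use $\zeta=i\im\zeta_{J+1}$, for which $|\zeta'|\le CN^{-3}$. After it
take zero. At each junction, $z$ jumps by $O^*(1/N)$, so $v$ jumps by $O^*(1/N)$ and
$v'$ by $O^*(1)$. Around each junction, $U$ is constant on an interval of length
$\ell/2$. Interpolating there between the two solutions with a smooth cutoff creates
an error $O^*(1)$ in \eqref{ode}. There are $O^*(1)$ junctions, and the claim follows.

Changes of size $O^*(1/N)$ in the $\Phi_j$, or in the $r_j$ with $j\le J$, affect
\eqref{goal} by $O^*(1/N)$. We ignore them, and in particular we take \eqref{trig} as
exact.

\smallskip\noindent\emph{Step 4. Tuning the spacers.}
The formulas above show that $\Phi_j=\nu S_j+H_j(\xi)$. Here $S_j-S_0$ is the integral
of $\sqrt U$ from $0$ to the center of the $j$-th barrier, computed with all
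$d_i=0$. The function $H_j$ is holomorphic and $O^*(1)$ on a polydisc
$|\xi_i|\le(\log N)^{-C}$. On such a polydisc, $r_j=\rho_j\hat r_j(\xi)$ for $j\le J$,
with $\hat r_j$ holomorphic, $\hat r_j(0)=1$ and $|\hat r_j|\le2$.

We have $\partial S_j/\partial\varkappa_j\ge c\mu\ell$, and $Q\mu\ell\to\infty$. So we
can choose $\varkappa_1,\varkappa_2,\dots$ successively in $[\frac13,\frac23]$ in such a
way that $QS_j=\pi\omega_j$ modulo $2\pi$. Next, changes of size $O^*(1/N)$ in the
$\varkappa_j$ allow us to add $\psi_j/\nu_0$ to $S_j$, for arbitrary
$\psi_j\in[0,2\pi]$. They alter $H_j$ by only $O^*(1/N)$. Hence, modulo $2\pi$,
\[
\Phi_j=\pi\omega_jn+\varphi_j+G_j(\xi),\qquad
G_j(\xi)=H_j(\xi)-H_j(0)+\psi_j\xi_1,
\]
where $\varphi_j-\psi_j$ is a fixed constant. Choose $\psi_{J+1}$ so that
$\varphi_{J+1}=\pi/2$.

Write $\arg\zeta_j=\Phi_j+\theta_j$ and
$X_j^\pm=\rho_je^{\pm i(2\pi\omega_jn+2\varphi_j)}$. Then $\theta_1=0$ and
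\begin{equation}\label{rec}
\theta_{j+1}=\theta_j+\frac1{2i}\log
\frac{1+X_j^-\hat r_j(\xi)e^{-2i(G_j(\xi)+\theta_j)}}
{1+X_j^+\hat r_j(\xi)e^{2i(G_j(\xi)+\theta_j)}} .
\end{equation}
Condition \eqref{goal} follows if $\mathcal M:=G_{J+1}(\xi)+\theta_{J+1}$ is
$O^*(1/N)$.

Regard $\mathcal M$ as a function of the $2J+2$ independent variables
$\xi_i,X_j^\pm$. By induction in \eqref{rec}, it is holomorphic and bounded by $1$ on
a polydisc of radius $(\log N)^{-C}$, uniformly in the $\psi_j$. It vanishes at the
origin. Its Taylor series has $O^*(1)$ terms of degree at most $D$, with coefficients
$O^*(1)$. At the actual values of the variables, the remaining terms add up to
$O^*(\eta^{2D})$.

Give weight $1$ to $\xi_i$ and weight $l_j$ to $X_j^\pm$. Consider a monomial of degree
at most $D$ and weight $l$ which is not a single $X_j^\pm$. By \eqref{trig} and the
choice of $\rho_j$, it is a trigonometric polynomial in $n$ with frequencies in
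$\mathcal F_l$ and coefficients $O^*(\eta^{l+2})$. It contains only variables
$X_j^\pm$ with $l_j<l$. Its Taylor coefficient depends on $\psi_j$, for $j\le J$, only
if it contains $X_j^\pm$, because step $j$ of \eqref{rec} is trivial when
$X_j^\pm=0$. Finally, the terms linear in $X_j^\pm$ add up to $-\im X_j^+$. The part
of weight $l$ is real, so it has the form
\[
\im\sum_{\omega\in\mathcal F_l}\Big(c_{l,\omega}-\eta^{l+1}
\sum_{j:\,(l_j,\omega_j)=(l,\omega)}e^{2i\varphi_j}\Big)e^{2\pi i\omega n},
\qquad c_{l,\omega}=O^*(\eta^{l+2}),
\]
where $c_{l,\omega}$ depends only on those $\psi_j$, $j\le J$, for which $l_j<l$. The
inner sum has two terms, so it can be given any value of modulus at most $2$.
Successively for $l=1,\dots,D$, we can therefore choose the $\psi_j$ with $l_j=l$ so
that the part of weight $l$ vanishes. What remains of $\mathcal M$ is
$O^*(\eta^{D})=O^*(1/N)$. This proves \eqref{goal} and Proposition
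\ref{circuit}.\qed

\section{Preliminaries to the proofs of Theorems \ref{thm1} and \ref{thm2}}\label{sec3}

In this section the metric is arbitrary.

\subsection{Localization operators and linear estimates}
For dyadic $N\ge1$, let $\Pi_N=\mathbf 1_{[N,2N)}(\sqrt{1-\Delta})$. The semiclassical
Strichartz estimate of \cite{BGT04}, summed over intervals of length $1/N$, gives
\begin{equation}\label{str}
\|e^{it\Delta}\Pi_Nf\|_{L^p(I;L^q)}\le C\big(|I|+N^{-1}\big)^{\frac1p}
N^{\frac32-\frac3q-\frac1p}\|f\|_{L^2}
\end{equation}
for the exponents in \eqref{bgt}. The projectors
$\chi_\lambda=\mathbf 1_{[\lambda,\lambda+1]}(\sqrt{-\Delta})$, $\lambda\ge1$, satisfy
\begin{equation}\label{cluster}
\|\chi_\lambda f\|_{L^2}\le C\lambda\|f\|_{L^1},\qquad
\|\chi_\lambda f\|_{L^2(B(x,r))}\le Cr^{1/2}\|f\|_{L^2}\quad(r\ge1/\lambda).
\end{equation}
The first bound is H\"ormander's \cite{Ho}. The second is proved in \cite[\S4]{So} for
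smoothed projectors, from which the sharp version follows at once.

By \cite[Proposition 2.1]{BGT04}, for $\varphi\in C_0^\infty(\R)$ the operator
$\varphi(-N^{-2}\Delta)$ is a semiclassical pseudodifferential operator, with symbol
supported where $|\xi|_g^2\in\operatorname{supp}\varphi$. Let $K_N$ be the operator with
kernel $N^3(1+Nd_g(x,y))^{-10}$. It follows that
\begin{equation}\label{kernel}
|w|^2+N^{-2}|\nabla w|^2\le CK_N(|w|^2)\qquad\text{if }w=\Pi_Nw .
\end{equation}

\subsection{Spaces of bounded quadratic variation}
For a right-continuous function $w:[0,T]\to L^2$, let $\|w\|_{V^2}^2$ be the supremum
of $\|w(t_0)\|^2+\sum_i\|w(t_i)-w(t_{i-1})\|^2$ over finite increasing sequences. Put
\[
\|u\|_{Y^s_T}^2=\sum_NN^{2s}\|e^{-it\Delta}\Pi_Nu\|_{V^2}^2 .
\]
This norm controls $\sup_t\|u(t)\|_{H^s}$. We need two facts from \cite{KT,HHK}.

First, if $\|w\|_{V^2}\le1$, then $w=\sum_{n\ge0}w_n$, where $w_n$ is a step function
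with at most $C4^n$ steps and $\sup_t\|w_n(t)\|\le C2^{-n}$. Second, for $j=0,1$,
\begin{equation}\label{dual}
\Big\|\int_0^te^{i(t-t')\Delta}G(t')\,dt'\Big\|_{Y^j_T}
\le C\sup_w\Big|\int_0^T\langle G,w\rangle_{H^j}\,dt\Big| ,
\end{equation}
where $w$ ranges over the elements of the unit ball of $Y^j_T$ with finitely many
dyadic components. This is seen by testing the increments of the integral against
step functions.

\section{Bilinear Strichartz estimates and applications}\label{sec4}

The metric is still arbitrary, and our aim is Theorem \ref{thm1}.

\subsection{A bilinear estimate for every metric}
Hani \cite{Ha} proved the next estimate without the factor $d^{-1/6}$. This factor
is what allows us to sum over $N_2$ at the $H^1$ level.

\begin{proposition}\label{bil}
Let $N_1\ge N_2$ and $d=\min(N_2,N_1/N_2)$. For $i=1,2$, let $j_i\in\{0,1\}$,
$w_i=e^{it\Delta}\Pi_{N_i}f_i$ and $u_i=N_i^{-j_i}\nabla^{j_i}w_i$. Then
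\[
\|u_1\otimes u_2\|_{L^2([0,1]\times M)}\le CN_2\,d^{-1/6}\|f_1\|_{L^2}\|f_2\|_{L^2}.
\]
\end{proposition}

\begin{proof}
Let $\psi\in\mathcal S(\R)$ have compactly supported Fourier transform and satisfy
$|\psi|\ge1$ on $[0,1]$. Split $f_1$ according to a partition of the spectrum of
$-\Delta$ into intervals of length $N_2^2$. The time frequencies of $\psi u_2$ are
$O(N_2^2)$, so the corresponding pieces of $\psi\,u_1\otimes u_2$ are almost orthogonal
in $L^2(\R\times M)$. It is therefore enough to treat one piece. Then $w_1$ is a sum of
$O(1+N_2^2/N_1)$ unit clusters. By \eqref{cluster} and the Cauchy--Schwarz inequality,
\[
\int_{B(x,1/N_2)}|w_1(t)|^2\le C\Big(\frac1{N_2}+\frac{N_2}{N_1}\Big)\|f_1\|_{L^2}^2
\le\frac Cd\|f_1\|_{L^2}^2 .
\]
Hence $\omega=K_{N_2}(|w_1(t)|^2)$ satisfies $\|\omega\|_{L^1}\le C\|f_1\|^2_{L^2}$ and
$\|\omega\|_{L^\infty}\le CN_2^3d^{-1}\|f_1\|^2_{L^2}$. The kernel of $K_{N_2}K_{N_1}$ is
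bounded by a multiple of that of $K_{N_2}$. So \eqref{kernel} yields
\[
\int_M|u_1|^2|u_2|^2\le C\int_M|w_2|^2\omega
\le C\|w_2\|_{L^6}^2\|\omega\|_{L^{3/2}}
\le CN_2d^{-1/3}\|w_2\|_{L^6}^2\|f_1\|_{L^2}^2 .
\]
By \eqref{str}, $\|\psi w_2\|_{L^2(\R;L^6)}^2\le CN_2\|f_2\|_{L^2}^2$, which concludes the
proof.
\end{proof}

\subsection{Using the bilinear estimate}

\begin{proposition}\label{prod}
For $T\le1$ and $j\in\{0,1\}$,
\[
\|u\,\nabla^jv\|_{L^2([0,T]\times M)}\le CT^{1/32}\|u\|_{Y^1_T}\|v\|_{Y^j_T}.
\]
\end{proposition}

\begin{proof}
Keep the notation of Proposition \ref{bil}, but suppose only that
$w_i=\Pi_{N_i}w_i$ and $\|w_i\|_{Y^0_T}\le1$. Decompose $e^{-it\Delta}w_i$ into step
functions, and let $u_{i,n}$ be the corresponding parts of $u_i$. Summing over pairs of
steps, Proposition \ref{bil} gives
\[
\|u_{1,n_1}\otimes u_{2,n_2}\|_{L^2}\le CN_2d^{-1/6}.
\]
Next, $\|e^{it\Delta}\Pi_Nf\|_{L^4([0,T]\times M)}\le CT^{1/8}N^{1/2}\|f\|_{L^2}$. This
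follows from \eqref{str} if $N\ge T^{-1/2}$, and from Sobolev's inequality otherwise.
With \eqref{kernel} we get $\|u_{i,n}\|_{L^4}\le CT^{1/8}N_i^{1/2}2^{-n/2}$. We also have
$\|u_{2,n}\|_{L^\infty}\le CN_2^{3/2}2^{-n}$ and $\|u_{1,n}\|_{L^2}\le CT^{1/2}2^{-n}$.
The better of the two resulting bounds is at most
\[
\|u_{1,n_1}\otimes u_{2,n_2}\|_{L^2}\le CT^{1/4}N_2d^{1/2}2^{-(n_1+n_2)/2}.
\]
Take the geometric mean of the two displays, with weights $7/8$ and $1/8$, and sum over
$n_1,n_2$. This gives $\|u_1\otimes u_2\|_{L^2}\le CT^{1/32}N_2d^{-1/12}$.

Now put $a_N=\|\Pi_Nu\|_{Y^1_T}$ and $b_N=\|\Pi_Nv\|_{Y^j_T}$. We have shown that
\[
\|\Pi_{N'}u\,\nabla^j\Pi_Nv\|_{L^2}\le CT^{1/32}a_{N'}b_N\times
\begin{cases}\min(N',N/N')^{-1/12},&N'\le N,\\ N/N',&N'\ge N.\end{cases}
\]
Let $C_0$ be a large constant. The terms with $N'\ge N/C_0$ are summed by Schur's test.
The others form the functions $G_N=(\sum_{N'<N/C_0}\Pi_{N'}u)\nabla^j\Pi_Nv$, and
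$\|G_N\|_{L^2}\le CT^{1/32}b_N\|u\|_{Y^1_T}$. Localize both factors of $G_N$ to a chart.
By the pseudodifferential description of Section \ref{sec3}, their Fourier transforms
are supported in $|\xi|\le CN/C_0$ and in $N/C\le|\xi|\le CN$ respectively, up to
errors which are $O(N^{-10})$ times their $L^2(M)$ norms. So, for $C_0$ large, the
$G_N$ are almost orthogonal up to summable errors, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
With $\omega=1+|u|+|v|$, assumption \eqref{growth} for $\alpha\le3$ gives
\[
|F(u)-F(v)|\le C\omega^2|u-v|,\qquad
|\nabla(F(u)-F(v))|\le C\omega^2|\nabla(u-v)|+C\omega|u-v||\nabla v| .
\]
Insert this in \eqref{dual}, apply the Cauchy--Schwarz inequality with one factor
$\omega$ on the test function, and use Proposition \ref{prod} twice. For $j=0,1$ we obtain
\[
\Big\|\int_0^te^{i(t-t')\Delta}(F(u)-F(v))\,dt'\Big\|_{Y^j_T}
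\le CT^{1/16}\big(1+\|u\|_{Y^1_T}+\|v\|_{Y^1_T}\big)^2\|u-v\|_{Y^j_T}.
\]
Since $F(0)=0$, the contraction principle gives a solution in
$Y^1_T\cap C([0,T];H^1)$, where $T$ depends only on a bound for $\|u_0\|_{H^1}$. The
same estimate gives uniqueness in this class. It also shows that, on bounded subsets
of $H^1$, the flow is Lipschitz both for the $H^1$ norm and for the $L^2$ norm.

Let $u_0\in H^2$. The classical local solution in $CH^2\cap C^1L^2$ belongs to the above
class, by \eqref{dual}. It conserves mass and energy, so \eqref{defoc} and the
Gagliardo--Nirenberg inequality bound its $H^1$ norm. Apply the $L^2$ Lipschitz bound to
$u$ and its time translates. On bounded time intervals this gives
$\|u_t(t)\|_{L^2}\le C\|u_t(0)\|_{L^2}$. Since
$\|F(u)\|_{L^2}\le C(1+\|u\|_{H^1}^3)$, we deduce
\begin{equation}\label{H2}
\|u(t)\|_{H^2}\le C(1+\|u_0\|_{H^2}),
\end{equation}
where $C$ depends only on the interval and on $\|u_0\|_{H^1}$. So $H^2$ solutions are
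global. By approximation, the conservation laws hold for $H^1$ data. Iterating the local
result, in both time directions, gives global existence and assertion (1). We take for
$Y$ the continuous $H^1$-valued functions which are in $Y^1$ on every compact interval.

If $\sigma\ge2$, the solution is locally bounded by \eqref{H2}, and the usual tame
estimate propagates $H^\sigma$. If $1<\sigma<2$, let $u^N$ be the solution with data
$\sum_{N'\le N}\Pi_{N'}u_0$. By (1) and \eqref{H2},
\[
\|u^{2N}(t)-u^N(t)\|_{H^1}+N^{-1}\|u^{2N}(t)-u^N(t)\|_{H^2}\le N^{1-\sigma}c_N,
\qquad(c_N)\in\ell^2 .
\]
Hence $u(t)\in H^\sigma$ by real interpolation.
\end{proof}

\section{Saturated Strichartz estimates and applications}\label{sec5}

We now take a metric as in Theorem \ref{thm3} and prove Theorem \ref{thm2}. The upper
and lower bounds at our disposal differ by a factor $N^{o(1)}$, and the nonlinearity
could destroy the refocusing of $f_j$. So we do not use $f_j$ itself. We select a scale
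at which the best Strichartz constant is almost additive in time, and we show that an
almost extremal function at this scale keeps its shape under the nonlinear flow.

Throughout, $p=\alpha+1\in(4,6]$, $\sigma=\frac{3p}2-4\in(2,5]$ and
$F_0(z)=|z|^{p-2}z$. Note that
\[
\frac\sigma p\le\frac56,\qquad\frac\sigma{p-2}=\frac32-\frac1{\alpha-1}>s .
\]

\subsection{Almost extremal solutions}
For $\lambda\ge1$ let $P=1-\lambda^{-2}\Delta$, $\|f\|_\pm=\|P^{\pm1/2}f\|_{L^2}$ and
$S_\lambda=\mathbf 1_{[0,\lambda]}(\sqrt{-\Delta})$. Define
\[
A(T,\lambda)=\sup_{\|f\|_+\le1}\int_0^T\!\!\int_M|e^{it\Delta}f|^p .
\]
Since $1<\sigma<p$, summing \eqref{str} over dyadic frequencies shows that
\[
a(T,\lambda):=\frac{A(T,\lambda)}{(T+1/\lambda)\lambda^\sigma}\le C .
\]

\begin{lemma}\label{scale}
There is a sequence of triples $(T,\lambda,\gamma)$ along which $T\to0$,
$\lambda\to\infty$, $\gamma\to0^+$, $T=\lambda^{-o(1)}$,
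$A:=A(T,\lambda)=\lambda^{\sigma+o(1)}$ and, uniformly in the real numbers $n,K\ge1$,
\begin{equation}\label{env}
A(T/n,K\lambda)\le(1+o(1))\Big(\frac1n+\frac1{KT\lambda}\Big)n^\gamma K^{\sigma+\gamma}A .
\end{equation}
\end{lemma}

\begin{proof}
By Theorem \ref{thm3}, there are $\epsilon=\epsilon_j\to0$ with $N_j^\epsilon\to\infty$,
$T_j\ge N_j^{-\epsilon}$ and $a(T_j,N_j)\ge N_j^{-\epsilon}$. Let $\gamma=\sqrt\epsilon$.
Choose $T\le T_j$ and $\lambda\ge N_j$ which maximize $a(T,\lambda)(T/\lambda)^\gamma$ in
this range, up to a factor $1+1/N_j$. Comparison with $(T/n,K\lambda)$ gives \eqref{env}.
Comparison with $(T_j,N_j)$ gives $a(T,\lambda)\ge\frac12N_j^{-\epsilon}$ and
$(T_j/T)(\lambda/N_j)\le N_j^{2\gamma}$.
\end{proof}

From now on $o(1)$ refers to this sequence, all other parameters being fixed, and $c$
denotes small positive constants depending only on $p$.

\begin{lemma}\label{extr}
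There is $f=S_{\lambda\log\lambda}f$ with $\|f\|_+=1$ and the following properties.
\begin{enumerate}
\item For $0<\theta<1$, $\ \|(e^{-i\theta P}-1+i\theta P)f\|_-\le C\theta^{1+c}+o(1)$.
\item Let $0<x<1$ and $\tau=xT$. Then $A_\tau:=A(\tau,\lambda)=(x+o(1))A$. Moreover,
uniformly for $\phi=e^{i\theta_0}e^{it_0\Delta}f$ with $\theta_0\in\R$ and
$0\le t_0\le T-\tau$,
\[
\Big\|\int_0^\tau e^{-it\Delta}F_0(e^{it\Delta}\phi)\,dt-A_\tau P\phi\Big\|_-=o(A_\tau).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Take $f$ with $\|f\|_+=1$ and $\int_0^T\!\int|e^{it\Delta}f|^p\ge(1-o(1))A$. By
\eqref{env} with $n=1$, for all $K\ge1$,
\[
\|e^{it\Delta}(1-S_{K\lambda})f\|_{L^p([0,T]\times M)}\le CK^{-1}A(T,K\lambda)^{1/p}
\le CK^{-1/7}A^{1/p}.
\]
Taking $K=\log\lambda$, we may replace $f$ by a multiple of $S_{\lambda\log\lambda}f$. The
same inequality gives $\|S_{K\lambda}f\|_+\ge1-CK^{-1/7}-o(1)$, and hence
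$\|(1-S_{K\lambda})f\|_+^2\le CK^{-1/7}+o(1)$. The left side in (1) is at most
$2\theta\|\min(1,\theta P)f\|_+$, and the choice $K=\theta^{-1/4}$ proves (1).

By \eqref{env} and monotonicity in $T$, we have $A(x'T,\lambda)\le(x'+o(1))A$ uniformly
for $x'\in[0,1]$. Apply this to the two components of $[0,T]\setminus[t_0,t_0+\tau]$. We
find
\[
(x-o(1))A\le\int_0^\tau\!\!\int_M|e^{it\Delta}\phi|^p\le A_\tau\le(x+o(1))A .
\]
Let $G$ be the integral in (2). By H\"older's inequality, $\|G\|_-\le A_\tau$. On the
other hand $\|P\phi\|_-=1$, and the scalar product of $G$ and $P\phi$ for the norm
$\|\cdot\|_-$ is $\int_0^\tau\!\int|e^{it\Delta}\phi|^p\ge(1-o(1))A_\tau$. Expanding
$\|G-A_\tau P\phi\|_-^2$ gives (2).
\end{proof}

\subsection{Using almost extremal solutions}
Suppose that the conclusion of Theorem \ref{thm2} is false. Then there are
$r_0,t_*,C_0>0$ such that any two smooth solutions on $[0,t]$, $t\le t_*$, whose data
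have $H^s$ norm less than $r_0$, satisfy
\begin{equation}\label{lip}
\|u(t)-\tilde u(t)\|_{H^s}\le C_0\|u(0)-\tilde u(0)\|_{H^s}.
\end{equation}
We denote by $\Phi_t$ the flow on smooth data.

\begin{lemma}\label{soft}
There are $r_1,C_1>0$ such that, for smooth $u_0,\tilde u_0$ of $H^s$ norm less than
$r_1$, the solutions exist on $[0,t_*]$ and satisfy there, for every $\lambda\ge1$,
\[
\|\Phi_tu_0\|_{H^2}\le C_1\|u_0\|_{H^2},\qquad
\|\Phi_tu_0-\Phi_t\tilde u_0\|_\pm\le C_1\|u_0-\tilde u_0\|_\pm .
\]
\end{lemma}

\begin{proof}
Let $u$ be a smooth solution on $[0,t]$, $t\le t_*$, with $\|u_0\|_{H^s}<r_1$. Let $L$ be
the real linear propagator from $0$ to $t$ of the linearized equation
$iv_t+\Delta v=F'(u)v$. Differentiating \eqref{lip} shows that $L$ has norm at most $C_0$
on $H^s$. By comparison with the zero solution, $\|u(t)\|_{H^s}\le C_0r_1$. Take $r_1$ so
small that this is less than $r_0$. Since $t'\mapsto\bar u(t-t')$ is a solution, $L^{-1}$
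also has norm at most $C_0$ on $H^s$.

As $F$ is a gradient, $L$ preserves the form $\im\int v\bar w$. By duality, $L$ and
$L^{-1}$ are bounded on $H^{-s}$. By interpolation they are bounded on $L^2$ and $H^1$,
hence for $\|\cdot\|_+$ uniformly in $\lambda$. By duality again, they are bounded for
$\|\cdot\|_-$.

The function $u_t$ solves the linearized equation, so
$\|u_t(t)\|_{L^2}\le C\|u_t(0)\|_{L^2}$. Also
\[
\|F(u)\|_{L^2}\le C\|u\|_{L^2}+C\|u\|_{L^{10}}^5
\le C\|u\|_{L^2}+C\|u\|_{H^1}^4\|u\|_{H^2}.
\]
For $r_1$ small, the equation and mass conservation now give the $H^2$ bound. This bound
implies existence on $[0,t_*]$. The last estimate follows by integrating $L$ along the
segment from $u_0$ to $\tilde u_0$.
\end{proof}

\begin{lemma}\label{step}
Let $x,\tau,\phi$ be as in Lemma \ref{extr}. Let $\theta>0$ be small, and define
$\kappa>0$ by $\kappa^{p-2}xA=\theta$. Then $\|\kappa\phi\|_{H^s}\to0$ and
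\[
\|\Phi_\tau(\kappa\phi)-\kappa e^{-i\theta P}e^{i\tau\Delta}\phi\|_-
\le\kappa\,(C\theta^{1+c}+o(1)).
\]
The constant $C$ and the smallness required of $\theta$ do not depend on $x$.
\end{lemma}

\begin{proof}
We have $\|\kappa\phi\|_{H^s}\le\lambda^{s-\sigma/(p-2)+o(1)}\to0$. By Lemma \ref{soft},
$u=\Phi_t(\kappa\phi)$ satisfies
\begin{equation}\label{apriori}
\|u(t)\|_+\le C\kappa,\qquad\|u(t)\|_{H^2}\le C\kappa\lambda^2\log\lambda .
\end{equation}
Let $w=\kappa e^{it\Delta}\phi$ and $\mathcal N=\kappa A_\tau^{1/p}$. Space-time norms are
taken on $[0,\tau]\times M$. Thus $\|w\|_{L^p}\le\mathcal N$, and we put
$\mathcal X=\|u\|_{L^p}/\mathcal N$.

For every $\epsilon>0$ we can write $F=F_0+F_1+F_2$ with $|F_1(z)|\le C_\epsilon|z|$ and
$|F_2(z)|\le\epsilon|z|^{p-1}$. Since $T\to0$, we may let $\epsilon\to0$ so slowly that
$\|F_1(u)\|_{L^1L^2}=o(\kappa)$.

We use the following standard fact. Let $\Pi$ be a spectral projector such that
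$e^{it\Delta}\Pi$ maps $L^2$ to $L^p(I\times M)$ with norm at most $B$. Then the Duhamel
integral of $\Pi G$ over $I$ has $L^p$ norm at most $B\|G\|_{L^1L^2}$, and also at most
$CB^2\|G\|_{L^{p'}}$. The second bound follows from the $TT^*$ argument and the
Christ--Kiselev lemma \cite{CK}. We distinguish three ranges of frequencies, $K\ge1$ being
dyadic.

\emph{Low frequencies.} For $\Pi=S_{K\lambda}$ we may take $B=2KA_\tau^{1/p}$. Since
$\kappa^{p-2}A_\tau=\theta+o(1)$, we get
\[
\mathcal N^{-1}\|S_{K\lambda}(u-w)\|_{L^p}\le CK^2(\theta\mathcal X^{p-1}+o(1)).
\]

\emph{Intermediate frequencies.} Let $K\le\lambda^{2/9}$ and
$\Pi=S_{2K\lambda}-S_{K\lambda}$. Divide $[0,\tau]$ into
$n=\lceil K^{\sigma+1/10}\rceil$ equal intervals. Since $\sigma\le5$, we have
$n\le xKT\lambda$. So \eqref{env} allows $B^p=CbA_\tau$ on each interval, where
$b=n^{\gamma-1}K^{\sigma+\gamma}\le K^{-1/20}$. Apply Duhamel's formula from the left end
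of each interval, where $\|\Pi u\|_{L^2}\le C\kappa/K$ by \eqref{apriori}. Summing in
$\ell^p$, and using $\ell^1\subset\ell^{p'}\subset\ell^p$, we obtain
\[
\mathcal N^{-1}\|\Pi u\|_{L^p}\le C\frac{(nb)^{1/p}}K+Cb^{2/p}\theta\mathcal X^{p-1}
+b^{1/p}o(1)\le CK^{-c}(1+\theta\mathcal X^{p-1}).
\]

\emph{High frequencies.} Let $K\ge\lambda^{2/9}$. By \eqref{apriori}, Sobolev's inequality
and $A_\tau=\lambda^{\sigma+o(1)}$,
\[
\mathcal N^{-1}\|(1-S_{K\lambda})u\|_{L^p}\le\lambda^{\frac1p+o(1)}K^{-\frac12-\frac3p}
\le\lambda^{\frac1{3p}-\frac19+o(1)}=o(1).
\]

The last two estimates hold for $w$ too. Altogether, for each fixed $K$,
\[
\mathcal N^{-1}\|u-w\|_{L^p}\le CK^{-c}+CK^2(\theta\mathcal X^{p-1}+o(1)).
\]
The same holds when the norms of $u$ and $u-w$ are taken on $[0,t]$, for any $t\le\tau$.
With $K=1$, a continuity argument gives $\mathcal X\le C$ for small $\theta$. With $K$ of
order $\theta^{-1/4}$, we then get
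$\|u-w\|_{L^p}\le(C\theta^c+o(1))\mathcal N$. Consequently
\[
\|F_0(u)+F_2(u)-F_0(w)\|_{L^{p'}}\le(C\theta^c+o(1))\mathcal N^{p-1}.
\]
The dual form of the definition of $A_\tau$ is
$\|\int_0^\tau e^{-it\Delta}G\,dt\|_-\le A_\tau^{1/p}\|G\|_{L^{p'}}$, and
$A_\tau^{1/p}\mathcal N^{p-1}=\kappa(\theta+o(1))$. Duhamel's formula and Lemma
\ref{extr}(2) therefore give
\[
\|e^{-i\tau\Delta}u(\tau)-\kappa(1-i\theta P)\phi\|_-\le\kappa(C\theta^{1+c}+o(1)).
\]
We conclude by Lemma \ref{extr}(1).
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm2}]
Fix $\Lambda\ge1$ and let $\kappa^{p-2}A=2\Lambda$. For a large integer $L$, put
$\tau=T/(2L)$, $\theta=\Lambda/L$ and
\[
\phi_k=e^{-ik\theta P}e^{ik\tau\Delta}f
=e^{-ik\theta}e^{ik(\tau+\theta\lambda^{-2})\Delta}f,\qquad0\le k\le L .
\]
Lemma \ref{step} applies to each $\phi_k$ with $k<L$. By \eqref{lip}, all the data which
occur below tend to $0$ in $H^s$. So Lemma \ref{soft} and a telescoping sum give
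\[
\|\Phi_{T/2}(\kappa f)-\kappa\phi_L\|_-
\le C_1\sum_{k<L}\|\Phi_\tau(\kappa\phi_k)-\kappa\phi_{k+1}\|_-
\le\kappa\big(C\Lambda(\Lambda/L)^c+o(1)\big).
\]
Since $L$ is arbitrary,
\begin{equation}\label{rot}
\|\Phi_{T/2}(\kappa f)-\kappa e^{-i\Lambda P}e^{iT\Delta/2}f\|_-=o(\kappa).
\end{equation}
As $\|Pf\|_-=1$, Lemma \ref{extr}(1) provides a fixed $\varepsilon>0$ such that eventually
$\|(e^{-i\varepsilon P}-1)f\|_-\ge\varepsilon/2$. Let $\kappa'$ correspond to
$\Lambda+\varepsilon$, so that $0<\kappa'-\kappa\le\kappa\varepsilon/\Lambda$. Apply
\eqref{rot} to both $\kappa$ and $\kappa'$, and use $\|f\|_-\le1$ and Lemma \ref{soft}. We
get
\[
\frac\varepsilon2-\frac\varepsilon\Lambda-o(1)
\le\frac1\kappa\|\Phi_{T/2}(\kappa'f)-\Phi_{T/2}(\kappa f)\|_-\le\frac{C_1\varepsilon}\Lambda .
\]
For $\Lambda=4(C_1+1)$ this is a contradiction.
\end{proof}

\end{document}
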